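\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Fourier-Mukai Transform of Special Lagrangian Cycles:\\
the Sharp Range of Phases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Leung, Yau and Zaslow transformed special Lagrangian sections of a semi-flat
torus fibration into deformed Hermitian-Yang-Mills (dHYM) connections. Over a
base torus of dimension $m\geq 3$, we find the phases $\theta$ at which the
section hypothesis can be replaced by a homological one. If
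$|\theta|\geq (m-2)\pi/2$, every special Lagrangian integral cycle homologous
to a multiple of a Lagrangian section is a sum of smooth sections, and has a
dHYM transform. At every other phase there is an embedded special Lagrangian
torus, Hamiltonian isotopic to a section, whose mirror line bundle has a
subsolution but no dHYM connection.

The obstruction can be implanted in any compact K\"ahler manifold. Every dHYM
solution of subcritical phase, other than a multiple of the K\"ahler form, is
destroyed by a suitable change of that form within its class, supported in an
arbitrarily small ball. Hence subcritical solvability is not a property of the
cohomology classes.
\end{abstract}

\tableofcontents

\section{Introduction}

This note asks how far the real Fourier-Mukai transform of Leung, Yau and
Zaslow \cite{lyz} extends when the A-cycle is not assumed to be a section.
On dual semi-flat torus fibrations \cite{syz}, their transform takes a smooth
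special Lagrangian section to a solution of the deformed Hermitian-Yang-Mills
(dHYM) equation of \cite{mmms}. Yamamoto \cite{yamamoto} extended it to cycles
fibered over affine subspaces of the base. In both cases the shape of the cycle
is prescribed. We prescribe only its homology class, and allow singularities
and multiplicities. The base is a torus of dimension $m\geq3$, and the
semi-flat K\"ahler metric is arbitrary.\footnote{The transform does not use
Ricci-flatness, and it has been customary since \cite{jy} to drop it. Over a
compact base it would force the metric to be flat; see Remark \ref{r:flat}.}

The answer depends on the phase $\theta\in(-m\pi/2,m\pi/2)$ of the class. It is
called subcritical, critical or supercritical according as $|\theta|$ is less
than, equal to or greater than $(m-2)\pi/2$. At critical and supercritical
phases, every special Lagrangian cycle homologous to a multiple of a Lagrangian
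section is a sum of smooth sections, so the transform identifies the entire
moduli spaces (Theorem \ref{t:large}). This may be compared with the uniqueness
theorems of Thomas-Yau \cite{ty} and Imagi \cite{imagi}, which rest on Floer
theory. The range is sharp. At each subcritical phase we construct an embedded
special Lagrangian torus which folds over the base, and whose mirror bundle has
no dHYM connection (Theorem \ref{t:fold}). In fact the correspondence fails,
for some metric, in every subcritical class that is not proportional to the
K\"ahler class (Theorem \ref{t:small}).

The examples also answer a question about the dHYM equation itself. At
supercritical and critical phases, its solvability on a compact K\"ahler
manifold is equivalent to the existence of a subsolution \cite{cjy,lin,fyz},
and to inequalities among intersection numbers \cite{chen,clt,flzz}. The
subcritical case was raised in \cite{cjy} and is the case left open in
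\cite{fyz}. Mirror symmetry suggests an algebraic criterion there too
\cite{cy}. Jacob and Sheu \cite{js} studied such criteria under Calabi
symmetry, and Charbonneau, Oliveira and Sena-Dias \cite{cos} ruled out several
candidates. We show that a subsolution does not suffice at any subcritical
phase, and that no criterion in terms of the classes is possible. On any
compact K\"ahler manifold of dimension at least three, a subcritical solution
persists for all K\"ahler forms in the class only if it is a multiple of the
K\"ahler form (Theorem \ref{t:kahler}).

Local singular solutions of the subcritical special Lagrangian equation are due
to Nadirashvili-Vl\u{a}du\c{t} \cite{nv}, Wang-Yuan \cite{wy}, Mooney-Savin
\cite{ms} and Mooney-Shankar \cite{msh}. From them we take the idea of passing
through a vertical tangent plane by a Legendre transform. Our task is to do
this on a closed manifold, and then to move the resulting obstruction to
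arbitrary classes and manifolds. Non-graphical special Lagrangians with Calabi
symmetry appear in \cite{js,stoppa}.

\section{A-cycles, B-cycles and their Phases}

Throughout, $m\geq3$ and $V$ is $\R^m$ or $\C^m$. A \emph{pair} is a matrix
$Z=G+iA$, where $G>0$ and $A$ are real symmetric (resp.\ Hermitian). In a
suitable basis of $V$ we have $Z=\diag(e^{i\theta_j})$ with
$|\theta_j|<\pi/2$; the numbers $\tan\theta_j$ are the eigenvalues of
$G^{-1}A$. We call the $\theta_j$ the \emph{angles} of $Z$, and
$\Theta(Z)=\sum\theta_j$ its \emph{phase}. The phase is the continuous branch
of $\arg\det Z$ on the convex set of pairs with $\Theta(I)=0$. So it is also
the sum of the principal arguments of the eigenvalues of $Z$, in any basis. We
use three standard properties.

\begin{itemize}
\item[(P1)] $\Theta$ is strictly increasing in $A$.
\item[(P2)] Restriction to a hyperplane changes $\Theta$ by less than $\pi/2$,
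by Cauchy interlacing. Hence a rank one change of $A$ changes $\Theta$ by less
than $\pi$.
\item[(P3)] $\Theta$ is uniformly Lipschitz on $\{G\geq cI\}$ for $c>0$, with
no bound on $A$. Indeed $d\Theta=\im\tr(Z^{-1}dZ)$ and $\|Z^{-1}\|\leq1/c$.
\end{itemize}

We write $\Hess u$ for $D^2u$ on $\R^m$ and for $(4u_{z_j\bar z_l})$ on
$\C^m$. The two agree on functions of $\re z$. A real $(1,1)$-form
$\frac i2\sum A_{jl}\,dz_j\wedge d\bar z_l$ is identified with its matrix, so
that $\Hess u=2i\partial\bar\partial u$ on a complex manifold.

\subsection{B-cycles}

Let $(X,\omega)$ be a compact connected K\"ahler $m$-fold. A smooth closed real
$(1,1)$-form $\alpha$ is a \emph{dHYM solution} if
$\im e^{-i\theta}(\omega+i\alpha)^m=0$ for a constant $\theta$, that is, if
$\Theta(\omega+i\alpha)$ is constant. A dHYM connection on a line bundle is a
unitary connection whose curvature is $i\alpha$ for such an $\alpha$. The
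linearization $L\psi=\re\tr(Z^{-1}\Hess\psi)$ of the phase is elliptic, with no
term of order zero. By the maximum principle, for fixed $\omega$ a class
contains at most one solution. By the implicit function theorem, solvability is
an open condition on $\omega$. We quote one deep result.

\begin{itemize}
\item[(E)] \emph{If $[\alpha]$ contains a solution of phase $\theta$, with
$|\theta|\geq(m-2)\pi/2$, for one K\"ahler form in $[\omega]$, then it does so
for every K\"ahler form in $[\omega]$.}
\end{itemize}
Indeed, solvability is then equivalent to numerical conditions on the two
classes. This is due to Chen \cite[Theorem 1.7]{chen} at supercritical phases
(see also \cite{clt}). At the critical phase it is Theorem 1.3 of the preprint
\cite{flzz} of Fu, Li, Zhang and Zhang, which builds on \cite{fyz}. None of our
subcritical results uses (E).

To rule out solutions we use semiconvex functions, those which locally become
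convex after adding a smooth function. Such a function is locally Lipschitz and
twice differentiable almost everywhere. By Jensen's lemma, each local maximum
is a limit of points, outside any given null set, at which $D^2v\leq o(1)$
\cite[Appendix]{cil}. The maximum of two semiconvex functions is semiconvex,
and its Hessian agrees with that of either one almost everywhere on the set
where it equals that one. We write $\Theta\succ\theta$ if the essential infimum
of $\Theta$ exceeds $\theta$.

\begin{lemma}\label{l:obstruction}
Suppose that $\int_X(\omega+i\alpha)^m\in e^{i\theta}\R_{>0}$, and that there
are a semiconvex $v$ and a smooth $v'$ with
\[
\Theta(\omega+i\alpha+i\Hess v)\succ\theta,\qquad
\Theta(\omega+i\alpha+i\Hess v')<\theta+\pi .
\]
Then $[\alpha]$ contains no dHYM solution for $\omega$, nor for any
cohomologous K\"ahler form sufficiently $C^0$-close to $\omega$.
\end{lemma}

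\begin{proof}
A solution $\alpha+\Hess h$ has constant phase $\theta'$, and
$\theta'\equiv\theta$ modulo $2\pi$ by integration. Jensen's lemma at a maximum
of $v-h$ gives $\theta'>\theta$. A minimum of $v'-h$ gives
$\theta'<\theta+\pi$. This is a contradiction. The hypotheses are open in $C^0$
by (P3).
\end{proof}

\subsection{A-cycles and the transform of a section}

Let $\Gamma,\Lambda\subset\R^m$ be lattices, and let $\Lambda^*$ be $2\pi$
times the dual of $\Lambda$. Put
\[
B=\R^m/\Gamma,\qquad M=B\times\R^m/\Lambda^*,\qquad W=B\times\R^m/\Lambda,
\]
with coordinates $x$, $(x,y)$ and $(x,\tilde y)$. Fix a constant matrix $G>0$.
A \emph{potential} is a smooth function $\phi$ with $D^2\phi>0$ and
$\phi-\frac12Gx\cdot x$ periodic. The manifold $W$ has complex coordinates
$x+i\tilde y$ and K\"ahler form $\omega_\phi=\Hess\phi$, whose class depends
only on $G$. The mirror $M$ has K\"ahler form $\sum dx_j\wedge dy_j$ and
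holomorphic volume form
\[
\Omega=d\zeta_1\wedge\dots\wedge d\zeta_m,\qquad
\zeta_j=\frac{\partial\phi}{\partial x_j}+iy_j .
\]
A \emph{special Lagrangian cycle} is a closed integral $m$-current in $M$ such
that, for a constant $\theta$, almost every oriented tangent plane is
Lagrangian and $e^{-i\theta}\Omega$ is real and positive on it. Equivalently,
it is calibrated by $\re e^{-i\theta}\Omega$ for the conformal multiple of the
K\"ahler metric in which this form has comass one \cite{hl}.

Let $A$ be a symmetric matrix with $A\Gamma\subset\Lambda^*$, and let $C_A$ be
the section $y=Ax$. Every Lagrangian section is homologous to some $C_A$. It is
then a graph $y=\nabla f$, with $f-\frac12Ax\cdot x$ linear plus periodic. Its
transform \cite{lyz} is the connection $d+i\sum y_j\,d\tilde y_j$ on a smooth
line bundle $L_A$ over $W$. A flat connection on the section is pulled back to
$W$ and added. The curvature is $i\Hess f$, while on the section
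\[
\Omega=\det(D^2\phi+iD^2f)\,dx_1\wedge\dots\wedge dx_m .
\]
So the section is special exactly when its transform is dHYM. Conversely, the
curvature of any dHYM connection on $L_A$ is invariant under translation in
$\tilde y$, by uniqueness, and so it comes from a special Lagrangian section.
The \emph{phase of the class} of $C_A$ is $\Theta(G+iA)$.

\section{Transform of A-cycles of Large Phase}

In this section $(m-2)\pi/2\leq\theta<m\pi/2$. Negative phases follow on
replacing $y$ by $-y$. We find a closed form which vanishes on one special
Lagrangian section and is nonnegative on every special Lagrangian plane,
graphical or not.

\subsection{A trigonometric inequality}

For $0<b<\pi$ and $t\in\R/\pi\Z$ put
\[
Q(b,t)=\cot b\,\sin^2t-\sin t\cos t .
\]
Suppose $b_1+b_2<\pi$ and write $c_j=\cot b_j$, so that $c_1+c_2>0$. Expanding
with $\cot(b_1+b_2)=(c_1c_2-1)/(c_1+c_2)$ gives
\begin{multline*}
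(c_1+c_2)\big[Q(b_1,t_1)+Q(b_2,t_2)-Q(b_1+b_2,t_1+t_2)\big]\\
=\big((c_1+c_2)\sin t_1\sin t_2-\sin(t_1+t_2)\big)^2\\
+\big(c_1\sin t_1\cos t_2-c_2\cos t_1\sin t_2\big)^2 .
\end{multline*}
Suppose the right side vanishes. If one $t_j$ is $0$, so is the other.
Otherwise, dividing by $\sin t_1\sin t_2$ gives two linear equations whose only
solution is $\cot t_j=c_j$. By induction on $k\geq2$, if $b_1+\dots+b_k<\pi$
then
\begin{equation}\label{e:subadd}
\sum_{j=1}^kQ(b_j,t_j)\geq Q\Big(\sum_{j=1}^kb_j,\sum_{j=1}^kt_j\Big),
\end{equation}
with equality only if $t_j=b_j$ for all $j$, or $t_j=0$ for all $j$.

It follows that
\begin{equation}\label{e:trig}
\sum_{j=1}^mQ(b_j,t_j)\geq0\qquad\text{if}\quad\sum b_j\leq\pi
\quad\text{and}\quad\sum t_j\equiv\sum b_j\pmod\pi,
\end{equation}
with the same two cases of equality. If $\sum b_j<\pi$, this is
\eqref{e:subadd} together with $Q(b,b)=0$. If $\sum b_j=\pi$, apply
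\eqref{e:subadd} with $k=m-1\geq2$ and use $Q(\pi-b,-t)=-Q(b,t)$.

When $0<t_j<\pi$ and $\sum t_j=\sum b_j$ as real numbers, \eqref{e:trig}
expresses the convexity of the level sets of $\Theta$ found by Yuan
\cite{yuan}. We need it on all the other branches as well.

\subsection{Transformation of a homologous cycle}

Let $\theta=\Theta(G+iA)$ and let $\phi$ be any potential. The constant form
$A$ is a dHYM solution for the flat metric $G$. By (E) there is a special
Lagrangian section $C_0=\{y=\nabla f_0\}$ for $\phi$, homologous to $C_A$, with
$\Theta(D^2\phi+iD^2f_0)=\theta$. Its translates in $y$ are also special
Lagrangian. They are the fibers of
\[
P=y-\nabla f_0:M\longrightarrow\R^m/\Lambda^* .
\]
Consider the closed form
\[
\eta=-\re\Big(e^{-i\theta}\sum_{j=1}^m
d\zeta_1\wedge\dots\wedge d\zeta_{j-1}\wedge dP_j\wedge d\zeta_{j+1}
\wedge\dots\wedge d\zeta_m\Big),
\]
which vanishes on $C_0$.

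Let $\Pi$ be an oriented Lagrangian plane at a point of $M$, with
$e^{-i\theta}\Omega|_\Pi>0$. After a linear change of $x$, and the dual change
of $y$, we may assume that $D^2\phi=I$ at this point and that $\Pi$ is spanned
by the vectors $\sin t_j\,\partial_{x_j}+\cos t_j\,\partial_{y_j}$. The value
of $d\zeta_j$ on the $j$th vector is $e^{i(\pi/2-t_j)}$. Hence
$\sum t_j\equiv m\pi/2-\theta$ modulo $\pi$, and
\[
\eta|_\Pi=q\,e^{-i\theta}\Omega|_\Pi,\qquad
q=\sum_j(a_j\sin^2t_j-\sin t_j\cos t_j),
\]
where $a=(a_j)$ is the diagonal of $D^2f_0$. Write the eigenvalues of $D^2f_0$
as $\cot b_j$ with $0<b_j<\pi$. Then $\sum b_j=m\pi/2-\theta\leq\pi$. By the
theorems of Schur and Birkhoff, $a$ is a convex combination of permutations of
$(\cot b_j)$. Since $q$ is affine in $a$, \eqref{e:trig} gives $q\geq0$.

Suppose $q=0$. One possibility is that every $t_j$ is $0$, so that $\Pi$ is
tangent to a fiber of $M\to B$. Otherwise every permutation occurring in the
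convex combination equals $(\cot t_j)$. Then $a=(\cot t_j)$ and
$|a|^2=\tr(D^2f_0)^2$, so $D^2f_0$ is diagonal and $\Pi=\ker dP$.

Now let $T$ be a special Lagrangian cycle homologous to $rC_A$, with $r\geq1$.
Integrating $\Omega$ shows that its phase is $\theta$ modulo $2\pi$. Since
$T(\eta)=r\int_{C_0}\eta=0$, we have $q=0$ almost everywhere on $T$. The closed
form $dP_1\wedge\dots\wedge dP_m$ also has integral zero over $T$. It vanishes
on $\ker dP$, and equals $i^{-m}\Omega$ on the fibers of $M\to B$. So the first
possibility occurs only on a null set. Almost every tangent plane of $T$ is
therefore $\ker dP$, oriented like $B$.

In the product coordinates $(x,P)$ this says that
$T=\mu\,\partial_{x_1}\wedge\dots\wedge\partial_{x_m}$ for a positive measure
$\mu$. The equation $\partial T=0$ says that $\mu=dx\otimes\nu$ for a finite
measure $\nu$ on $\R^m/\Lambda^*$. For a Borel set $E$, the restriction of $T$
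to $P^{-1}(E)$ is integer rectifiable and projects to $\nu(E)[B]$. Thus $\nu$
takes integer values, and is a sum of $r$ Dirac masses. In other words, $T$ is
a sum of $r$ translates of $C_0$.

Give each distinct translate a flat unitary bundle of rank equal to its
multiplicity. The direct sum of the transforms has rank $r$ and curvature
$F=i\Hess f_0\otimes\mathrm{Id}$, so $F^{0,2}=0$ and
$\im e^{-i\theta}(\omega_\phi+F)^m=0$. Finally, all dHYM connections on $L_A$
have the same curvature. Up to gauge they form a torsor under
$\mathrm{Hom}(\Gamma,U(1))\times\mathrm{Hom}(\Lambda,U(1))$. The first factor
changes the flat connection on the section, and the second translates the
section. We have proved the following.

\begin{theorem}\label{t:large}
Suppose $|\Theta(G+iA)|\geq(m-2)\pi/2$. For every potential $\phi$ and every
$r\geq1$, the special Lagrangian cycles homologous to $rC_A$ are exactly the
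sums of $r$ translates of one smooth section. Each of them, with any flat
unitary bundles as above, transforms to a rank $r$ solution of the dHYM
equations. For $r=1$ the transform is a bijection from all special Lagrangian
cycles in the class, with flat $U(1)$ connections, to all dHYM connections on
$L_A$, both modulo gauge.
\end{theorem}

\begin{remark}\label{r:flat}
If $\det D^2\phi$ is constant, then $\phi$ is quadratic and the conclusion
holds at every phase. For $T$ has the same mass as $rC_A$, so it is calibrated
by the constant simple form dual to $C_A$, and its tangent planes are parallel
to $C_A$. The examples below are therefore necessarily curved.
\end{remark}

\section{A Folded A-cycle at Each Small Phase}

In this section we fix $|\theta|<(m-2)\pi/2$ and construct the cycle and the
potential together. The cycle will be almost vertical in one direction. After
rescaling, the special Lagrangian equation becomes a perturbation of Laplace's
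equation, and the first correction produces the fold.

Choose nonzero angles $\theta_2,\dots,\theta_m\in(-\pi/2,\pi/2)$ with
\begin{equation}\label{e:angles}
\frac\pi2+\theta_2+\dots+\theta_m=\theta,\qquad\theta_2+\theta_3<0 .
\end{equation}
This is possible precisely because $\theta$ is subcritical. Put
$\lambda_j=\tan\theta_j$. For a small parameter $\varepsilon>0$ and an unknown
constant $c$, define $z_j$ by
\[
z_2^{-1}=1-i\tan(\theta_2-\varepsilon c),\qquad
z_j^{-1}=1-i\lambda_j\quad(j\geq3).
\]

\subsection{The equation}

Write $x=(s,x')$ with $x'=(x_2,\dots,x_m)$. The indices $j,l$ now run from $2$
to $m$. We parametrize the cycle by $(p,x')\in\R^m/\Z^m$. Subscripts $p,s,j,l$
on functions denote derivatives, and we put $\Delta'=\sum\partial_j^2$ and
$\Delta=\partial_p^2+\Delta'$. A function
\[
H=\tfrac12Sp^2-\tfrac12|x'|^2+\text{periodic},\qquad S>0,
\]
generates the Lagrangian
\[
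C_H:\qquad s=H_p,\qquad y_1=\varepsilon p,\qquad
y_j=(\im z_j)x_j-\varepsilon H_j .
\]
We take $\Gamma=S\Z\times\Z^{m-1}$, $A=\diag(\varepsilon/S,\im z_j+\varepsilon)$
and $\Lambda^*=A\Gamma$. Then $C_H$ is an embedded torus in $M$, because
$(y_1,x')$ determines $(p,x')$. The periodic part of
$\varepsilon H(y_1/\varepsilon,x')$ is a function on $M$, and its Hamiltonian
flow carries $C_A$ to $C_H$.

We seek $H$ even in $p$, and a potential of the form
\begin{equation}\label{e:phi}
\phi=\tfrac12\sum(\re z_j)x_j^2+\varepsilon^2U(s,x').
\end{equation}
Rather than prescribe $U$, we prescribe the difference $\kappa=U_s-s$ along
$C_H$. It will be a smooth function of $(p,x')$, odd in $p$, equal to a
multiple of $p$ plus a periodic function. Define
\begin{equation}\label{e:tN}
t=H_p+\kappa,\qquad\mathcal U=\int_0^pt\,s_p\,dp,\qquad
N^j=\mathcal U_j-t\,s_j .
\end{equation}
In section \ref{s:metric} we check that $\mathcal U=U(s,x')$ for a smooth
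function $U$, with $U_s=t$ and $U_j=N^j$. Differentiating \eqref{e:tN} gives
$N^j_p=t_js_p-t_ps_j$, so
\begin{align*}
N^j&=\int_0^p(\kappa_jH_{pp}-\kappa_pH_{pj})\,dp\\
&=\big[\kappa_jH_p-\kappa_pH_j\big]_0^p
+\int_0^p(\kappa_{pp}H_j-\kappa_{pj}H_p)\,dp .
\end{align*}
The first integrand is odd and periodic, so $N^j$ is even and periodic. The
second line shows that $H\mapsto N^j$ is a bounded affine map from $C^{2,1/2}$
to $C^{1,1/2}$. Thus no derivatives are lost.

Along $C_H$ the complex coordinates are to be
\[
\zeta_1=i\varepsilon(p-i\varepsilon t),\qquad
\zeta_j=z_jx_j-i\varepsilon H_j+\varepsilon^2N^j .
\]
Their Jacobian with respect to $(p,x')$ is
$i\varepsilon z_2\cdots z_m\mathcal D$, where
\[
\mathcal D=\det\left[I-i\varepsilon
\begin{pmatrix}t_p&t_l\\H_{pj}/z_j&H_{jl}/z_j\end{pmatrix}
+\varepsilon^2\begin{pmatrix}0&0\\N^j_p/z_j&N^j_l/z_j\end{pmatrix}\right].
\]
The argument of the Jacobian is $\theta+\varepsilon\Phi$, where
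$\Phi=\varepsilon^{-1}\arg\mathcal D-c$. The equation to be solved is $\Phi=0$.
Expanding $\log\det$ to second order gives
\begin{gather}
\Phi=-\Delta H-\kappa_p-c+\varepsilon E+O(\varepsilon^2),\label{e:Phi}\\
E=-\sum_j\lambda_j\Big(N^j_j+t_jH_{pj}+\sum_lH_{jl}^2\Big).\label{e:E}
\end{gather}
Here $\Phi$ depends smoothly on $\varepsilon$, $c$ and $H\in C^{2,1/2}$, also
across $\varepsilon=0$. It takes values in the even periodic functions of class
$C^{0,1/2}$.

\subsection{Solution of the equation}

Let $J_0=\{|p-\frac14|\leq\frac1{10}\}$ and $J=(J_0\cup-J_0)+\Z$. Let $D$ be
the ball $|x'|\leq\frac1{10}$ in the torus $\R^{m-1}/\Z^{m-1}$, and put
$K=J\times D$. We take $\kappa=\kappa^0+\varepsilon\kappa^1$. The two terms
will be read off from the first two terms $H^0+\varepsilon H^1$ that we want the
solution to have.

\emph{Order zero.} Choose smooth periodic functions $\rho(x')$, $a(p)$, $b(p)$
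of mean zero, with $a$ and $b$ even, such that
\begin{itemize}
\item $-1<\rho\leq1$ and $\{\rho=1\}=D$;
\item $-1<a\leq1$, $\{a=1\}=J$, and $a''<0$ just outside $J$;
\item $b=p-\frac14$ near $J_0$.
\end{itemize}
This can be done because $D$ and $J/\Z$ have measure less than $\frac12$. Solve
$\Delta'g=(m-1)\rho$. Let $h(x')$ be a smooth periodic function equal to
$x_2x_3$ near $D$. Put
\[
H^0=\Psi(p)-\tfrac12|x'|^2+a(p)g(x')+\delta\,b(p)h(x').
\]
Then $-\Delta'H^0=(m-1)(1-a\rho)-\delta b\Delta'h$, and $1-a\rho$ has a
positive lower bound over $\supp\Delta'h$. Fix $\delta>0$ small. Let $\Psi$ be
even, with $\Psi''$ a large multiple of a periodic function that is positive
off $J$ and equals $-a''$ near $J$. Let $S$ be the mean of $\Psi''$. We obtain
\begin{equation}\label{e:zero}
\begin{aligned}
H^0_{pp}&\geq0,&&\text{with equality exactly for }p\in J,\\
-\Delta'H^0&\geq0,&&\text{with equality exactly on }K.
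\end{aligned}
\end{equation}
The mean of $\Delta H^0$ in $p$ is the constant $S-(m-1)$. So
$\kappa^0=-\int_0^p\Delta H^0\,dp$ has the required form.

From now on $E$ denotes \eqref{e:E} evaluated at $(H^0,\kappa^0)$. On
$J_0\times D$ we have $s_p=t_p=0$ for these data. Hence $N^j$, $t$ and $H^0_p$
are independent of $p$ there, and $H^0_p=\delta x_2x_3+\text{const}$. By
\eqref{e:angles},
\begin{equation}\label{e:Epp}
E_{pp}=-2\delta^2(\lambda_2+\lambda_3)=:2m\,e_0>0\qquad\text{on }J_0\times D .
\end{equation}
This sign is the source of the fold.

\emph{Order one.} Put $\bar p=p-\frac14$. Let $R(x')$ be smooth and periodic,
equal to $|x'|^2$ on $D$ and at least $\frac1{100}$ off $D$. Fix
$0<\sigma\leq\frac1{40}$, small enough for \eqref{e:psi} below; this is a
condition depending only on $m$. Let $c_1$ be the mean of $E$. We claim that
there is a smooth even periodic $H^1$ with
\begin{gather}
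H^1_{pp}=e_0(\bar p^{\,2}+R-\sigma^2)\quad\text{for }p\in J_0,\label{e:H1a}\\
\Delta H^1=E-c_1\ \text{ on }K,\qquad
\int_0^1(E-c_1-\Delta H^1)\,dp=0\ \text{ for all }x'.\label{e:H1b}
\end{gather}
Start with any solution of \eqref{e:H1a}. By \eqref{e:Epp}, the function
$E-c_1-\Delta H^1$ is affine in $p$ on $J_0\times D$. Remove it by adding
$g_0(x')+p\,g_1(x')$ to $H^1$, which amounts to two Poisson equations on $D$.
Extend $H^1$ to be even and periodic. Finally add $\beta(p)g_2(x')$, where
$\beta$ is even and periodic, has mean one, and vanishes near $J$. The last
condition becomes a Poisson equation for $g_2$ on the torus, solvable by the
choice of $c_1$. This proves the claim. We normalize $H^1$ to have mean zero.

Put $\kappa^1=\int_0^p(E-c_1-\Delta H^1)\,dp$, an odd periodic function. Then
\begin{equation}\label{e:kappa}
\kappa_p=0\quad\text{on }K .
\end{equation}

\emph{The exact solution.} At $(\varepsilon,H,c)=(0,H^0,0)$ we have $\Phi=0$,
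and the derivative in $(H,c)$ is $(\psi,\dot c)\mapsto-\Delta\psi-\dot c$. This
is an isomorphism when $\psi$ ranges over even periodic functions of mean zero.
The implicit function theorem solves $\Phi=0$ for small $\varepsilon$. By
\eqref{e:Phi} and the definition of $\kappa^1$, the solution satisfies
\begin{equation}\label{e:sol}
H=H^0+\varepsilon H^1+O(\varepsilon^2)\ \text{ in }C^{2,1/2},\qquad
c=\varepsilon c_1+O(\varepsilon^2).
\end{equation}

To see that $H$ is smooth, include a translation of $\kappa$ in $x'$ among the
parameters of the implicit function theorem. By uniqueness, the corresponding
solution is obtained by translating the periodic part of $H$. It depends
smoothly on the translation, so every $x'$-derivative of $H$ is of class
$C^{2,1/2}$. The equation $\Phi=0$ can be solved pointwise for $H_{pp}$, as a
smooth function of $p$, $x'$, $H_{pj}$, $H_{jl}$ and $N^j_l$. Induction on the
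number of $p$-derivatives now gives $H\in C^\infty$.

\subsection{The potential}\label{s:metric}

Let $K'\subset K$ be the union of the open balls of radius $2\sigma$ about the
points $(\pm\frac14,0)$ and their translates. By \eqref{e:sol},
\[
s_p=H^0_{pp}+\varepsilon H^1_{pp}+O(\varepsilon^2),\qquad
t_p=-\Delta'H^0+\varepsilon(H^1_{pp}+\kappa^1_p)+O(\varepsilon^2).
\]
The leading terms are nonnegative by \eqref{e:zero}. Where either of them
vanishes outside $K'$, the corresponding coefficient of $\varepsilon$ is
$H^1_{pp}\geq3e_0\sigma^2$. By compactness there is $c_0>0$ such that, for
small $\varepsilon$,
\begin{equation}\label{e:pos}
s_p\geq c_0\varepsilon,\quad t_p\geq c_0\varepsilon\quad\text{off }K',
\qquad\text{while}\quad s_p(\tfrac14,0)<0 .
\end{equation}
Thus $C_H$ folds, and is not a section.

We must show that $\mathcal U$ is nevertheless a function of $(s,x')$. For
$|x'|\leq2\sigma$ and $p\in J_0$,
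\[
s(p,x')-s(\tfrac14,x')
=\varepsilon e_0\big[\tfrac13\bar p^{\,3}+(|x'|^2-\sigma^2)\bar p\,\big]
+O(\varepsilon^2).
\]
The bracket is odd in $\bar p$. Its absolute value is below $9\sigma^3$ for
$|\bar p|\leq2\sigma$, and it exceeds $17\sigma^3$ at $\bar p=4\sigma$. With
\eqref{e:pos}, this shows that $s(\cdot,x')$ maps the interior of each
component of $J$ strictly between its values at the two ends. It is increasing
between the components. So there are two cases for a point $(s,x')$ of $\R^m$.
Either it has a single preimage, lying off $K'$, or all its preimages lie in
the interior of one component of $K$. On such a component $\kappa=\kappa(x')$
by \eqref{e:kappa}, and therefore
\begin{equation}\label{e:UK}
\mathcal U=\tfrac12s^2+\kappa(x')\,s+(\text{a smooth function of }x').
\end{equation}
In both cases $\mathcal U=U(s,x')$ with $U$ smooth, $U_s=t$ and $U_j=N^j$. We
have $U_{ss}=t_p/s_p$ in the first case and $U_{ss}=1$ in the second. Hence
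$U_{ss}\geq c_0'\varepsilon$ everywhere, with $c_0'>0$ independent of
$\varepsilon$.

The functions $s-Sp$ and $t-(m-1)p$ are odd and periodic. So the $p$-derivative
of $\mathcal U-(m-1)s^2/2S$ is odd and periodic, and $U-(m-1)s^2/2S$ is
$\Gamma$-periodic. Thus \eqref{e:phi} has quadratic part
$G=\diag(\varepsilon^2(m-1)/S,\re z_j)$.

For convexity we use the frame $X_1=\partial_s$, $X_j=\partial_j+s_j\partial_s$
at the image of $(p,x')$. The quantities
\begin{equation}\label{e:bounded}
U_{ss}s_p=t_p,\qquad D^2U(X_1,X_j)=t_j,\qquad D^2U(X_j,X_l)=N^j_l+s_jt_l
\end{equation}
are bounded independently of $\varepsilon$. In this frame, therefore,
\begin{equation}\label{e:Dphi}
D^2\phi=\begin{pmatrix}\varepsilon^2U_{ss}&O(\varepsilon^2)\\
O(\varepsilon^2)&\diag(\re z_j)+O(\varepsilon^2)\end{pmatrix}.
\end{equation}
The Schur complement of the lower block is at least
$c_0'\varepsilon^3-O(\varepsilon^4)>0$. So $\phi$ is a potential, and $C_H$ is
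special Lagrangian for it.

\subsection{The mirror bundle}\label{s:mirror}

Put $Z=G+iA$. Where $s_p>0$, the cycle is locally a graph
$y=\nabla f_{\rm loc}$, with
$f_{\rm loc}=\frac12\sum(\im z_j)x_j^2+\varepsilon(ps-H)$. In the same frame,
\begin{equation}\label{e:Df}
D^2f_{\rm loc}=\begin{pmatrix}\varepsilon/s_p&0\\
0&\diag(\im z_j)-\varepsilon(H_{jl})\end{pmatrix}.
\end{equation}
For $0\leq\tau\leq1$ let $Z_\tau=(1-\tau)Z+\tau(D^2\phi+iD^2f_{\rm loc})$. By
\eqref{e:bounded}--\eqref{e:Df}, its first entry is
$i\varepsilon k(1+O(\varepsilon))$, where $k=(1-\tau)/S+\tau/s_p$ has a
positive lower bound independent of $\varepsilon$. The rest of its first row is
$O(\varepsilon)$. After dividing $X_1$ by $\sqrt{\varepsilon k}$ we have,
uniformly,
\[
Z_\tau=\diag(i,z_2,\dots,z_m)+O(\sqrt\varepsilon).
\]
Summing the arguments of the eigenvalues gives, for small $\varepsilon$,
\begin{equation}\label{e:path}
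\Theta(Z_\tau)=\theta+o(1),\qquad
\Theta(Z_\tau+i\,dx_2^2)\geq\theta+\gamma_0,
\end{equation}
with a constant $\gamma_0>0$. The first relation removes the ambiguity of
$2\pi$ between $\Theta(Z_1)$ and the argument of $\Omega$ on the cycle.
Integrating $\Omega$ gives $\Theta(Z)\equiv\theta$ modulo $2\pi$, so it also
shows that $\Theta(Z)=\theta$. Notice that \eqref{e:path} remains valid for any
perturbation of $H$ for which $D^2H$ and the left sides of \eqref{e:bounded}
stay bounded. We use two such perturbations, keeping $\phi$ fixed.

\emph{A subsolution.} Recall from \cite{cjy} that a subsolution is a smooth
form in the class whose $m-1$ smallest angles have sum greater than
$\theta-\pi/2$ at every point. Fix a cutoff $\chi$, equal to $1$ on the ball of
radius $\frac1{20}$ about $(\frac14,0)$ and supported in the open ball of
radius $\frac1{10}$. Let $\psi=e_0\sigma^2\chi\,(\bar p^{\,2}-|x'|^2)$,
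extended to be even and periodic. For small $\sigma$, \eqref{e:H1a} gives
\begin{equation}\label{e:psi}
H^1_{pp}+\psi_{pp}>0,\qquad H^1_{pp}-\Delta'\psi>0\qquad\text{on }K .
\end{equation}
By the first inequality and \eqref{e:pos}, $C_{H+\varepsilon\psi}$ is a smooth
section. Off $K$ it coincides with $C_H$ and has phase $\theta$, so the
subsolution inequality holds there. Its part parametrized by $K$ lies over the
region where \eqref{e:UK} holds. So its phase is still given by \eqref{e:Phi},
and equals $\theta-\varepsilon^2\Delta\psi+O(\varepsilon^3)$. By
\eqref{e:Dphi} and \eqref{e:Df} with $U_{ss}=1$, its largest angle there is
$\frac\pi2-\varepsilon^2(H^1_{pp}+\psi_{pp})+O(\varepsilon^3)$. The other
angles have sum
\[
\theta-\frac\pi2+\varepsilon^2(H^1_{pp}-\Delta'\psi)+O(\varepsilon^3)
>\theta-\frac\pi2 .
\]
The transform of this section is therefore a subsolution. We now fix
$\varepsilon$.

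\emph{An obstruction.} Perturbing $H$ by a periodic function is a Hamiltonian
deformation of $C_H$. The first variation of the argument of $\Omega$ is a
nonzero multiple of the induced Laplacian of that function, plus first order
terms (compare \cite{ty}). Take a small closed ball in $\{s_p<0\}$. Solve the
Dirichlet problem that makes this variation equal to $1$ on the complement of
the ball, and extend the solution smoothly. Adding a small multiple of it to
$H$, we get a function $\widehat H$ and a constant $\gamma\in(0,\gamma_0)$ with
the following properties. Inside the ball $\widehat H_{pp}<0$. Outside it, the
argument of $\Omega$ on $C_{\widehat H}$ is at least $\theta+\gamma$. Moreover
\eqref{e:path} holds for $\widehat H$.

We select the top sheet, as with the graph selectors of \cite{chaperon}:
\[
f(s,x')=\tfrac12\sum(\im z_j)x_j^2
+\varepsilon\max_p\big(ps-\widehat H(p,x')\big).
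\]
Then $f$ is semiconvex, and $v=f-\frac12Ax\cdot x$ is $\Gamma$-periodic. By
Sard's theorem, almost every point is both a point of twice differentiability
of $f$ and a regular value of $(p,x')\mapsto(\widehat H_p,x')$. At such a point
a maximizing $p$ has $\widehat H_{pp}>0$, so $(p,x')$ lies outside the ball.
The corresponding $f_{\rm loc}$ touches $f$ from below, so
$D^2f\geq D^2f_{\rm loc}$. Put $w=(\phi-\frac12Gx\cdot x)+iv$. By (P1) and
\eqref{e:path}, almost everywhere and for all $\tau\in[0,1]$,
\begin{equation}\label{e:seed}
\Theta(Z+D^2w)\geq\theta+\gamma,\qquad
\Theta(Z+\tau D^2w+i\,dx_2^2)\geq\theta+\gamma .
\end{equation}
On the span of $X_2,\dots,X_m$ the pair $D^2\phi+iA$ is
$\diag(z_j)+O(\varepsilon)$. By (P2), $\Theta(D^2\phi+iA)<\theta+\pi$. So Lemma
\ref{l:obstruction} applies on $W$, with $v'=0$. To summarize:

\begin{theorem}\label{t:fold}
For every $m\geq3$ and $|\theta|<(m-2)\pi/2$ there are a semi-flat pair $M,W$,
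a potential $\phi$ and a section $C_A$ whose class has phase $\theta$, with the
following properties. The manifold $M$ contains a smooth embedded special
Lagrangian torus which is Hamiltonian isotopic to $C_A$ and is not a section.
The bundle $L_A$ has a subsolution, but it has no dHYM connection.
\end{theorem}

\begin{remark}
There is a linear precedent for the fold. In three-dimensional periodic
conductivity, the Jacobian of the harmonic coordinates can change sign
\cite{bmn}.
\end{remark}

\section{B-cycles of Small Phase Depend on the Metric}

The example above lives in one special class. In this section we localize its
obstruction and carry it to every pair of the same phase whose angles are not
all equal. The arguments are the same for $V=\R^m$ and $V=\C^m$.

\subsection{Barriers}

A \emph{barrier} for a pair $Z=G+iA$ consists of a bounded open set
$\mathcal O\ni0$ in $V$, a real function $u\in C_c^\infty(\mathcal O)$, and a
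semiconvex function $v$ near $\overline{\mathcal O}$, such that
\begin{gather*}
G+\Hess u>0,\qquad\Theta\big(Z+\Hess(u+iv)\big)\succ\Theta(Z)
\quad\text{on }\mathcal O,\\
v>0\ \text{ on }\supp u\cup\{0\},\qquad v<0\ \text{ on }\partial\mathcal O .
\end{gather*}
Whether a barrier exists depends only on the angles of $Z$. The first lemma
inserts a barrier into a solution. The second extracts one from periodic data.

\begin{lemma}\label{l:graft}
Let $X$ be a compact connected complex manifold, or a quotient of $V$ by a
lattice. Let $Z(x)$ be a smooth field of pairs on $X$ with constant phase
$\theta$, and suppose that $Z(x_0)$ has a barrier. Then there are a smooth $u$
and a semiconvex $v$ such that $Z+\Hess u$ is a field of pairs and
\[
\Theta\big(Z+\Hess(u+iv)\big)\succ\theta\quad\text{on }X .
\]
Outside an arbitrarily small neighborhood of $x_0$ we can arrange that $u=0$
and $v=v^\flat$, where $v^\flat\in C^\infty(X)$ is arbitrarily small in $C^2$.
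\end{lemma}

\begin{proof}
Let $(\mathcal O,u_0,v_0)$ be the barrier. In coordinates centered at $x_0$,
put $u=r^2u_0(x/r)$ and $v_r=r^2v_0(x/r)$. By (P3) we can fix $r$ so small that
$Z+\Hess u$ is a field of pairs and $\Theta(Z+\Hess(u+iv_r))\succ\theta$ on
$r\mathcal O$. Take a small closed ball $D$ about $x_0$ on which $v_r>0$. Let
$L$ be the linearization of the phase at $Z(x)$. Solve the Dirichlet problem
$L\psi=1$ outside $D$, and extend $\psi$ smoothly. If $v^\flat$ is a small
positive multiple of $\psi$, then $\Theta(Z+i\Hess v^\flat)\succ\theta$ off
$D$.

Put $v=v^\flat+\max(v_r,0)$, with the second term extended by zero outside
$r\mathcal O$. Where that term is positive, the required inequality follows
from (P3) once $v^\flat$ is small. The remaining set avoids $D\cup\supp u$, and
$\Hess v=\Hess v^\flat$ almost everywhere on it.
\end{proof}

\begin{lemma}\label{l:cutoff}
Let $Z=G+iA$ have phase $\theta$. Let $w,w^\flat$ be complex functions on $V$,
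periodic for a lattice and equal near the boundary of a fundamental cell.
Suppose that their imaginary parts are semiconvex, and that each real part $u$
is smooth with $G+\Hess u>0$. Suppose that for some $\gamma>0$ and some real
linear function $\ell$, almost everywhere and for all $\tau\in[0,1]$,
\[
\Theta(Z+\Hess w)\geq\theta+\gamma,\qquad
\Theta\big(Z+\tau\Hess w^\flat+\tfrac i2\Hess\ell^2\big)\geq\theta+\gamma .
\]
Then $Z$ has a barrier.
\end{lemma}

\begin{proof}
Let $n=\dim_\R V$. Choose a basis $\ell_1,\dots,\ell_n$ of real linear
functions, all close to $\ell$. By (P3), each satisfies the second hypothesis
with $\gamma/2$ in place of $\gamma$. Let $\mathcal Q_a=\{\max_k|\ell_k|\leq a\}$.

Use linear coordinates in which the linearization $L$ at $Z$ is the Laplacian.
Choose $R$ with $\mathcal Q_2\subset\{|x|<R\}$, and let
$\mathcal O=\{|x|<2R\}$. Let $\psi$ equal $|x|^{-n}-R^{-n}$, modified inside
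$\mathcal Q_{1/2}$ so as to be smooth and positive there. Then $L\psi>0$ off
$\mathcal Q_{1/2}$. Fix $\delta>0$ so small that
$\Theta(Z+i\delta\Hess\psi)\succ\theta$ on $\mathcal O\setminus\mathcal Q_1$,
and that adding $i\delta\Hess\psi$ changes the phases in the hypotheses by at
most $\gamma/4$.

For $0<d<\frac12$, let $\beta$ be an even smooth function on $\R$ with
$\beta(0)=0$ and $0\leq\beta''\leq1$. Require that $\beta''=1$ on $[1,1+2d]$,
and that $\beta''(t)=0$ unless $1-d\leq|t|\leq1+3d$. Then
$0\leq\beta(t)\leq4d|t|$. Fix $d$ so small that
\[
v_0=\delta\psi+\sum_k\beta(\ell_k)
\]
is negative on $\partial\mathcal O$. It is positive on $\mathcal Q_2$. Let
$0\leq\chi\leq1$ be a cutoff equal to $1$ on $\mathcal Q_{1+d}$ and supported
in the interior of $\mathcal Q_{1+2d}$.

Tile $V$ by fundamental cells scaled by a small $r$. Let $w_r$ be $r^2w(x/r)$
on the cells meeting $\mathcal Q_1$, and $r^2w^\flat(x/r)$ on the others. Put
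\[
u+iv=\chi w_r+iv_0 .
\]
Then $u$ is smooth and $v$ is semiconvex. Since $w$ and $w^\flat$ are
Lipschitz, $\Hess(\chi w_r)=\chi\Hess w_r+O(r)$. For small $r$ it follows that
$G+\Hess u>0$, and $v=v_0+O(r^2)$ has the required signs.

There remain three regions in which to check the phase. By (P1) we may discard
any of the convex terms $\beta(\ell_k)$. On cells meeting $\mathcal Q_1$ we
have $\chi=1$, and the first hypothesis gives
$\Theta\geq\theta+3\gamma/4-O(r)$. On the rest of $\mathcal Q_{1+2d}$ some
$\beta''(\ell_k)$ equals $1$, and the second hypothesis with $\tau=\chi$ gives
$\Theta\geq\theta+\gamma/4-O(r)$. Outside $\mathcal Q_{1+2d}$ we have $\chi=0$,
and $\Theta\geq\Theta(Z+i\delta\Hess\psi)\succ\theta$.
\end{proof}

By \eqref{e:seed}, Lemma \ref{l:cutoff} applies to the pair $Z$ of section
\ref{s:mirror}, with $w^\flat=w$ and $\ell=x_2$. For $V=\C^m$ we regard these
as functions of $\re z$. One angle of that pair is close to $\pi/2$ and another
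is negative. So at each subcritical phase, some pair with unequal angles has a
barrier.

\subsection{Moving the angles}

We now use oscillations in a single direction, the laminates familiar from
convex integration (see \cite{msv}). Here they give exact solutions.

Let $Z=\diag(e^{i\theta_1},\dots,e^{i\theta_m})$, and suppose that
$\theta_j=\mu+\delta$ and $\theta_l=\mu-\delta$ with $\delta>0$. Put
$\xi=e_j+e_l$, and consider the line
\[
Z(t)=Z+te^{i\mu}\xi\xi^T,\qquad t>-\tfrac12\cos\delta .
\]
Its block in the places $j,l$ is $e^{i\mu}$ times the pair
\[
\begin{pmatrix}\cos\delta+t&t\\t&\cos\delta+t\end{pmatrix}
+i\begin{pmatrix}\sin\delta&0\\0&-\sin\delta\end{pmatrix}.
\]
The angles of this pair are $\pm\delta(t)$, where
\[
\tan^2\delta(t)=\frac{\sin^2\delta}{\cos^2\delta+2t\cos\delta}.
\]
As $t$ increases, $\delta(t)$ decreases from $\pi/2$ to $0$. Let
$\mathcal I\ni0$ be the open interval on which $|\mu|+\delta(t)<\pi/2$. For
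$t\in\mathcal I$, the matrix $Z(t)$ is a pair with the same phase $\theta$ as
$Z$, in which $\theta_j,\theta_l$ have been replaced by $\mu\pm\delta(t)$.

Suppose that $Z(t_0)$ has a barrier for some $t_0\in\mathcal I$. We claim that
$Z$ has one. Choose a smooth function $\rho$ of period one such that $\rho''$
takes values in $\mathcal I$ and attains $t_0$. Put
$w_0=e^{i\mu}\rho(\xi\cdot\re x)$. For each $\tau\in[0,1]$ the periodic field
$Z+\tau\Hess w_0=Z(\tau\rho'')$ has constant phase $\theta$. Apply Lemma
\ref{l:graft} to $Z+\Hess w_0$ on the quotient torus, at a point where
$\rho''=t_0$, and put
\[
w=w_0+u+iv,\qquad w^\flat=w_0+iv^\flat .
\]
These agree near the boundary of a fundamental cell centered at that point, and
$w$ satisfies the first hypothesis of Lemma \ref{l:cutoff}. For any
$\ell\neq0$, adding $\frac i2\Hess\ell^2$ raises the phase of the compact
family $Z(\tau\rho'')$ by a definite amount. So the second hypothesis holds
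when $v^\flat$ is small, and the claim follows.

Thus the existence of a barrier is unaffected when two unequal angles are
replaced by two other unequal angles with the same sum. Let $\mathcal A_\theta$
be the set of vectors in $(-\pi/2,\pi/2)^m$ with sum $\theta$ whose entries are
not all equal. It is a convex open set of dimension $m-1\geq2$ with one point
removed, so it is connected. At a point of $\mathcal A_\theta$, the vectors
$e_j-e_l$ with $\theta_j\neq\theta_l$ span the tangent space. Hence every
nearby point is reached by $m-1$ small replacements. The set of points having a
barrier is therefore open and closed in $\mathcal A_\theta$, and we have seen
that it is nonempty. In conclusion:
\begin{equation}\label{e:all}
\begin{gathered}
\text{\emph{every pair of subcritical phase whose angles}}\\
\text{\emph{are not all equal has a barrier.}}
\end{gathered}
\end{equation}

\subsection{General K\"ahler manifolds}

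Let $\alpha$ be a dHYM solution of subcritical phase $\theta$ on $(X,\omega)$.
If its angles are equal at every point, then $\alpha=\tan(\theta/m)\,\omega$.
In that case $\tan(\theta/m)\,\omega'$ is a solution for each K\"ahler form
$\omega'\in[\omega]$.

Otherwise take a point $x_0$ where the angles are not all equal. By
\eqref{e:all} and Lemma \ref{l:graft} we get a K\"ahler form
$\omega'=\omega+\Hess u$, with $u$ supported near $x_0$, and a semiconvex $v$
with $\Theta(\omega'+i\alpha+i\Hess v)\succ\theta$. To apply Lemma
\ref{l:obstruction} we need $v'$. In a coordinate ball about $x_0$ put
$v'=-k\,\chi(|x|^2)$. Here $\chi$ is nondecreasing, and $\chi(|x|^2)$ equals
$|x|^2$ near $\supp u$ and is constant near the boundary of the ball. Extend
$v'$ by a constant. For large $k$, the phase of $\omega'+i\alpha+i\Hess v'$ on
$\supp u$ is close to $-m\pi/2$. Elsewhere $\omega'=\omega$, and $\Hess v'$ is
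a nonpositive form plus a form of rank at most one. So the phase there is less
than $\theta+\pi$, by (P1) and (P2). Lemma \ref{l:obstruction} and (E) now give
the following.

\begin{theorem}\label{t:kahler}
Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension
$m\geq3$, and let $\alpha$ be a dHYM solution of phase $\theta$. Then
$[\alpha]$ contains a solution for every K\"ahler form in $[\omega]$ if and
only if
\[
|\theta|\geq(m-2)\frac\pi2\qquad\text{or}\qquad\alpha\in\R\,\omega .
\]
In all other cases there is a K\"ahler form $\omega'\in[\omega]$, equal to
$\omega$ outside an arbitrarily small ball, such that $[\alpha]$ contains no
solution, of any phase, for $\omega'$ or for any form in $[\omega]$
sufficiently $C^0$-close to $\omega'$.
\end{theorem}

In particular, no stability condition that depends only on $X$, $[\omega]$ and
the holomorphic line bundle can characterize the existence of dHYM connections
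at subcritical phases.

\subsection{Return to the A-cycles}

Let the class of $C_A$ have subcritical phase $\theta$, with $A\notin\R G$. Run
the preceding argument on $B$, with $V=\R^m$, and pull the functions back to
$W$. We get a potential $\phi_1$ for which $L_A$ has no dHYM connection. Join
it to $\phi_0=\frac12Gx\cdot x$ by a segment of potentials $\phi_\tau$.
Solvability is open and holds at $\tau=0$. So there is a least $\tau_*>0$ at
which it fails.

For $\tau<\tau_*$ we have special Lagrangian sections homologous to $C_A$. They
are calibrated, so each has mass $\mathrm{vol}(B)\,|\det(G+iA)|$ in its own
calibrating metric. These metrics converge as $\tau\to\tau_*$. By the
Federer-Fleming compactness theorem \cite{federer}, a subsequence of the
sections converges to an integral cycle $T$ homologous to $C_A$. By lower
semicontinuity the mass of $T$ is at most
$\mathrm{vol}(B)\,|\det(G+iA)|=T(\re e^{-i\theta}\Omega)$. So $T$ is
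calibrated, and we obtain the converse of Theorem \ref{t:large}.

\begin{theorem}\label{t:small}
Suppose $|\Theta(G+iA)|<(m-2)\pi/2$ and $A\notin\R G$. Then for some potential
the class of $C_A$ contains a special Lagrangian cycle, while $L_A$ has no dHYM
connection. In particular this cycle is not a smooth section. Thus, for
$A\notin\R G$, the conclusion of Theorem \ref{t:large} holds for all potentials
if and only if $|\Theta(G+iA)|\geq(m-2)\pi/2$.
\end{theorem}

\begin{remark}
If $A=cG$, the section $y=c\nabla\phi$ is special for every potential. When its
phase is subcritical, we do not know whether the multiples of its class can
contain special Lagrangian cycles other than sums of its translates. Singular
fibers, and classes which are not multiples of a section, are not treated here.
\end{remark}

\end{document}
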